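\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\SC}{\mathbf{SC}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pl}{\lambda^{O(1)}}
\newcommand{\congest}{\textsf{CONGEST}}

\title{Distributed Laplacian Solving with Polylogarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Laplacian system on a network with $n$ nodes and diameter $D$ can be solved to accuracy $\eps$ in $O((D+\sqrt n\log^{O(1)}n)\log(1/\eps))$ rounds of the \congest{} model. Earlier solvers, due to Forster et al.\ and to Anagnostides et al., lose a factor $n^{o(1)}$. The core of our algorithm takes $\log^{O(1)}n\cdot\log(1/\eps)$ rounds of the Minor-Aggregation model. For $\eps=n^{-O(1)}$ it is therefore universally optimal, up to polylogarithmic factors, on minor-free networks and on networks of known topology.

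We also prove that the factor $\log(1/\eps)$ cannot be made additive. For $n^{0.51}\le D\le n^{0.6}$ and $7\log n\le\log(1/\eps)\le n^{0.02}$, our bounds determine the round complexity up to a constant factor: it is $\Theta(D\log(1/\eps)/\log n)$.

The algorithm builds a chain of minors along which a solver can be moved in either direction at additive cost. This replaces the recursion responsible for the $n^{o(1)}$ loss by a loop of logarithmic length.
\end{abstract}

\section{Introduction}

When a graph is spread over many machines, the cost of computing on it is often dominated by communication. The \congest{} model~\cite{Pel00} measures this cost in synchronous rounds, in each of which every edge carries $O(\log n)$ bits. Many global problems need $\widetilde\Omega(\sqrt n+D)$ rounds on networks with $n$ nodes and hop diameter $D$~\cite{DHK12}. This bound has been matched up to polylogarithmic factors for minimum spanning trees~\cite{KP98}, approximate shortest paths~\cite{RGH22} and minimum cuts~\cite{DEMN21,GZ22}.

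Laplacian systems, the basic numerical primitive of graph optimization since the work of Spielman and Teng~\cite{ST14}, have been missing from this list. Let $G=(V,E,w)$ be the connected network, with integer weights in $[1,n^{O(1)}]$. Its Laplacian $\cL$ is given by $x^\top\cL x=\sum_{uv\in E}w_{uv}(x_u-x_v)^2$. Each node $v$ holds an integer $b_v$ of magnitude $n^{O(1)}$, and $\sum_vb_v=0$. To \emph{solve the system to accuracy} $\eps\le1/2$, each node must output a number $x_v$ such that
\[
\|x-\cL^\dagger b\|_{\cL}\le\eps\,\|b\|_{\cL^\dagger}.
\]
Forster, Goranci, Liu, Peng, Sun and Ye~\cite{FGL21} did this in $n^{o(1)}(\sqrt n+D)\log(1/\eps)$ rounds and proved a lower bound of $\widetilde\Omega(\sqrt n+D)$. Anagnostides, Lenzen, Haeupler, Zuzic and Gouleakis~\cite{ALH22} adapted that solver to the topology of the network, but kept the factor $n^{o(1)}$. Our main result makes this factor polylogarithmic on the term $\sqrt n$ and removes it from the term $D$.

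\begin{theorem}\label{thm:main}
There are a constant $c$ and a randomized \congest{} algorithm that, with high probability, solves a Laplacian system to accuracy $\eps$ in
\[
O\left(\bigl(D+\sqrt n\log^cn\bigr)\left\lceil\frac{\log(1/\eps)}{\log(2+D/\sqrt n)}\right\rceil\right)
\]
rounds. In particular it takes $\tO(\sqrt n+D)\log(1/\eps)$ rounds, and it takes $O(D)$ rounds if $D\ge n^{0.51}$ and $\eps=n^{-O(1)}$.
\end{theorem}

The theorem rests on a solver in the Minor-Aggregation model~\cite{ZGY22}, which we recall in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:ma}
With high probability, a Laplacian system can be solved to accuracy $\eps$ in $\log^{O(1)}n\cdot\log(1/\eps)$ Minor-Aggregation rounds.
\end{theorem}

The earlier lower bounds do not grow as $\eps$ decreases. We prove one that does.

\begin{theorem}\label{thm:lb}
Let $n$ be large, let $1\le d\le n^{0.6}$ be an integer, and let $7\log n\le\log(1/\eps)\le n^{0.02}$. Every \congest{} algorithm that solves Laplacian systems to accuracy $\eps$ with probability at least $1/2$ needs $\Omega(d\log(1/\eps)/\log n)$ rounds on some $n$-node network of diameter $\Theta(d)$.
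\end{theorem}

By~\cite{FGL21}, Theorem~\ref{thm:main} is optimal up to polylogarithmic factors whenever $\log(1/\eps)$ is polylogarithmic. For $\eps$ as in Theorem~\ref{thm:lb}, it is optimal up to polylogarithmic factors if $\sqrt n\le D\le n^{0.6}$, and up to a constant factor if $n^{0.51}\le D\le n^{0.6}$. We do not determine the dependence on smaller-than-quasipolynomial $\eps$ outside these ranges, and we do not obtain a deterministic solver. The exponent $c$ is large and has not been optimized.

\subsection{Applications}
Theorem~\ref{thm:ma} gives $\tO(D)\log(1/\eps)$ rounds on planar and other minor-free networks. When the topology is known it gives $\tO(\SQ(G))\log(1/\eps)$ rounds, where $\SQ(G)$ is the shortcut quality~\cite{GH16,HWZ21}. Both bounds improve those of~\cite{ALH22}. The factor $n^{o(1)}$ in de Vos's minimum cost flow algorithm~\cite{Vos23} also becomes polylogarithmic. See Section~\ref{sec:impl}.

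\subsection{Related Work}
\paragraph{Distributed Graph Algorithms.}
The closest results are~\cite{FGL21,ALH22}. From~\cite{FGL21} we take the plan of representing every intermediate graph as a minor of the network. The Minor-Aggregation model and its tree primitives are from~\cite{ZGY22,GZ22}. Our lower bound network is a variant of the one in~\cite{DHK12}. Round-limited pointer chasing~\cite{NW93} was brought to such networks by Nanongkai, Das Sarma and Pandurangan~\cite{NDP11}.

\paragraph{Laplacian Solvers.}
The parallel solvers of~\cite{PS14,KLP16} also traverse a chain of accurate approximations once per application, but their graphs are not minors of the input. We handle non-terminal vertices with Vaidya's maximum spanning tree preconditioner (see~\cite{BGH06}), and cut the tree at the critical vertices of Gazit, Miller and Teng~\cite{GMT88}. Passing through a sequence of matrices, each within a factor two of the next, is an idea from~\cite{LMP13,KLM14}. Scaling up a spanning tree appears in~\cite{KMP11}.

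\paragraph{Vertex Sparsification.}
Li and Schild~\cite{LS18} showed that Schur complements can be approximated by small minors, by randomly deleting and contracting edges of small influence on the terminals. A version that treats many weakly interacting edges at once, based on flow localization~\cite{SRS18}, is given in~\cite{FGL21}. Bravo-Hermsdorff and Gunderson~\cite{BG19} studied random reweightings that preserve $\cL^\dagger$ in expectation, and our delete-or-double rule is one of these. We replace localization by a bound on random principal submatrices in the spirit of~\cite{Tro08}. The main new point is that each step of our chain can be crossed by a solver in both directions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
Logarithms are binary, and $\|\cdot\|$ is the Euclidean or spectral norm. We write $\|x\|_A=\sqrt{x^\top Ax}$, and $A\approx_\mu B$ if $e^{-\mu}A\preceq B\preceq e^\mu A$. Graphs may have parallel edges, loops are discarded, and the degree of a vertex is its number of incident edges. The letter $n$ always denotes the size of the original network, which we assume is large.

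Every connected graph has a \emph{ground} vertex $z$. We write $L$ for its Laplacian with row and column $z$ removed, so $L\succ0$. Vectors are extended by $x_z=0$. Then $L^{-1}b$ and $\cL^\dagger b$ differ by a constant vector and $\|b\|_{L^{-1}}=\|b\|_{\cL^\dagger}$, so it suffices to work with $L$.

The algorithm has one parameter, a power of two $\lambda$ with $C_0\log n\le\lambda\le n$, where $C_0$ is a sufficiently large constant. We set
\[
\alpha=\lambda^{-6},\qquad \eta=\lambda^{-10},\qquad k=100\lambda^{10}.
\]

\paragraph{Schur complements.}
Let $T\ni z$ be a set of \emph{terminals} and $F=V\setminus T$. We write $Y[T]$ for the principal submatrix of $Y$ on $T\setminus\{z\}$. The Schur complement $\SC(G,T)$ is the quadratic form that maps $x\in\mathbb R^T$ to the least energy of an extension of $x$ to $V$. After grounding at $z$, its matrix is the inverse of $L^{-1}[T]$.

Let $Z$ be $L[F]^{-1}$ padded with zeros. Since $ZLZ=Z$, the matrices
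\[
\Pi_0=L^{1/2}ZL^{1/2},\qquad \Pi_1=I-\Pi_0
\]
are orthogonal projections, and $\Pi_1$ has rank $|T|-1$. The next lemma says that a solver for $L$ can be assembled from a solver on $F$ and any operator that is correct on $T$.

\begin{lemma}\label{lem:twolevel}
Let $0\preceq Y\preceq\kappa L^{-1}$ with $\kappa\ge1$, and let $Y[T]\approx_\mu L^{-1}[T]$ with $\mu\le2$. Let $(1-\gamma)Z\preceq\tilde Z\preceq Z$ with $\gamma\kappa\le1/60$. Then
\[
M=\tilde Z+(I-\tilde ZL)\,Y\,(I-L\tilde Z)\ \approx_{\mu+60\gamma\kappa}\ L^{-1}.
\]
\end{lemma}
\begin{proof}
The matrix $Q=I-ZL$ annihilates vectors supported on $F$, so $QYQ^\top=PY[T]P^\top$ for a matrix $P$ independent of $Y$. Also $L^{1/2}QL^{-1/2}=\Pi_1$. Hence
\[
M^*:=Z+QYQ^\top\approx_\mu Z+QL^{-1}Q^\top=L^{-1}.
\]
Put $\hat Y=L^{1/2}YL^{1/2}$ and $\mathcal E=L^{1/2}(Z-\tilde Z)L^{1/2}$, so that $\|\hat Y\|\le\kappa$ and $\|\mathcal E\|\le\gamma$. Then
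\[
L^{1/2}(M-M^*)L^{1/2}=-\mathcal E+\mathcal E\hat Y\Pi_1+\Pi_1\hat Y\mathcal E+\mathcal E\hat Y\mathcal E
\]
has norm at most $4\gamma\kappa$. As $L^{-1}\preceq e^2M^*$, the matrix $M$ lies between $(1\pm30\gamma\kappa)M^*$.
\end{proof}

\paragraph{Matrix Analysis Tools.}
We use Richardson iteration and the matrix Bernstein inequality.

\begin{lemma}\label{lem:rich}
If $A\succ0$ and $\kappa^{-1}A^{-1}\preceq M\preceq A^{-1}$, then $M_r=\sum_{i<r}(I-MA)^iM$ satisfies $(1-e^{-r/\kappa})A^{-1}\preceq M_r\preceq A^{-1}$.
\end{lemma}
\begin{proof}
We have $A^{1/2}M_rA^{1/2}=I-(I-A^{1/2}MA^{1/2})^r$.
\end{proof}

\begin{lemma}[\cite{Tro12}]\label{lem:bern}
Let $X_i$ be independent symmetric $q\times q$ matrices with $\|X_i\|\le\rho$. Each of the following holds with probability at least $1-2qe^{-\lambda}$.
\begin{enumerate}
\item If $\E X_i=0$ and $\|\sum_i\E X_i^2\|\le\sigma^2$, then $\|\sum_iX_i\|=O(\sigma\sqrt\lambda+\rho\lambda)$.
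\item If $X_i\succeq0$ and $\|\sum_i\E X_i\|\le\nu$, then $\|\sum_iX_i\|=O(\nu+\rho\lambda)$.
\end{enumerate}
\end{lemma}

\paragraph{Minor-Aggregation model.}
In this model~\cite{ZGY22}, vertices and edges are processors. A round begins by contracting any chosen set of edges. Each resulting supervertex aggregates values held by its members, who all learn the result. Each edge between two supervertices then learns both results and contributes to a second aggregate at each of its ends. Values have $\log^{O(1)}n$ bits. We only use sums and minima, and these can be computed on $B$-bit values in $O(B)$ rounds by splitting the values into pieces. The following facts are known.

\begin{lemma}[\cite{ZGY22,GZ22}]\label{lem:ma}
\leavevmode
\begin{enumerate}
\item With high probability, a Minor-Aggregation round can be simulated in $\tO(\sqrt n+D)$ \congest{} rounds. The cost is $\tO(D)$ if the network excludes a fixed minor, and $\tO(\SQ(G))$ if all nodes know its topology.
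\item A Minor-Aggregation algorithm can be run on any minor of the network with constant overhead.
\item Computing a maximum weight spanning tree, rooting a tree, and computing all subtree sums or all ancestor sums take $\log^{O(1)}n$ Minor-Aggregation rounds.
\end{enumerate}
\end{lemma}

One can also identify an arbitrary vertex set $K$ into a single vertex with constant overhead. To do so, mark the supervertices that meet $K$, and combine their aggregates in an extra round in which every edge is contracted. Until Section~\ref{sec:congest}, ``round'' means Minor-Aggregation round.

\paragraph{Operators and precision.}
An \emph{operator of cost $R$} is a fixed symmetric matrix $M$, stored implicitly, such that $x\mapsto Mx$ can be evaluated in $R$ rounds. A \emph{Dirichlet operator} for $(G,T)$ is an operator $\tilde Z$ with $(1-e^{-\lambda})Z\preceq\tilde Z\preceq Z$.

The graphs we construct are stored exactly: their resistances $1/w_e$ are dyadic rationals with $\pl$ bits. Each of our operators is defined exactly by such data. It is evaluated in $\pl$ successive linear steps, with coefficients of magnitude at most $2^{\pl}$ and $n^{O(1)}$ terms per sum. Rounding all coefficients and intermediate values to $B$ fractional bits therefore changes the output by at most $2^{\pl-B}(1+\|x\|_\infty)$. Some $B=\pl$ makes this less than $e^{-\lambda}$ on all inputs we use. Numerical outputs are used only in Lemma~\ref{lem:sketch} and in the next lemma, and both tolerate this error. Elsewhere we treat arithmetic as exact.

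\begin{lemma}\label{lem:refine}
Let $L$ be the input matrix and $M\approx_\mu L^{-1}$, where $1/\lambda\le\mu\le1/10$. The system can be solved to accuracy $\eps$ with $O(\lceil\log(1/\eps)/\log(1/\mu)\rceil)$ applications of $M$ and $L$ to vectors with $\pl$-bit entries.
\end{lemma}
\begin{proof}
Assume $b\ne0$, and let $\theta\in[2\mu,4\mu)$ be a power of two. Start from $x_0=0$ and $r_0=b$. We maintain $r_j=b-Lx_j$ and $\|r_j\|_{L^{-1}}\le\theta^j\|b\|_{L^{-1}}$.

The entries of $\theta^{-j}r_j$ have magnitude $n^{O(1)}$. Compute $y\approx M\theta^{-j}r_j$ in fixed precision. Since $\|b\|_{L^{-1}}\ge n^{-O(1)}$, the rounding error has $L$-norm at most $\theta\|b\|_{L^{-1}}/3$. Compute $Ly$ exactly, and let each node set $x_{j+1}=x_j+\theta^jy$ and $r_{j+1}=r_j-\theta^jLy$ in its own memory. As $\|I-L^{1/2}ML^{1/2}\|\le e^\mu-1\le2\theta/3$, the invariant is preserved. Finally, $\|x_j-L^{-1}b\|_L=\|r_j\|_{L^{-1}}$.
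\end{proof}

\section{Overview}

\paragraph{The source of the loss.}
Given a suitable chain of shrinking minors, a Laplacian system is solved by one pass down the chain and back. The difficulty is that each minor is sampled using effective resistances in the previous one, and computing these requires a solver. In~\cite{FGL21} that solver comes from a recursive call on a much smaller graph. The cost is multiplied at each level of this recursion.

\paragraph{Reversible steps.}
Our step from a graph $G_i$ to the next graph $G_{i+1}$ has three properties. The two Laplacians agree up to a constant factor. Their Schur complements onto a small set $T$ agree very closely. Finally, deleting $T$ cuts a maximum spanning tree into small pieces, so the systems on $V\setminus T$ are easy in \emph{both} graphs. Lemma~\ref{lem:twolevel} then converts a solver for either graph into a solver for the other, with a single call and additive overhead.

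\paragraph{A loop in place of recursion.}
Suppose we have any solver for $G_0$. Moving it down the chain provides all the solvers needed to build the chain. Once the chain ends in a single vertex, we move the trivial solver back up. The result is a new solver for $G_0$ that is accurate, and whose cost does not depend on the cost of the old one. It is still a good preconditioner after the weights change by a factor of two. So we begin with a spanning tree and raise the other edges to their true weights in $O(\log n)$ doublings, rebuilding the chain each time.

\paragraph{Accuracy of one step.}
A step removes an $\Omega(\alpha)$ fraction of the edges, so the chain has $O(\lambda/\alpha)$ steps and each must have error much smaller than $\alpha/\lambda$. We delete or double a sparse random set of edges, with probabilities that keep the inverse unbiased. The fluctuation on $T$ is small because $|T|$ is much smaller than $\alpha$ times the number of edges.

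\section{Full Algorithm and Analysis}

\subsection{Building Blocks}
In the next three lemmas, $G=(V,E,w)$ is a connected graph with $m\le n^2$ edges, and $K\ni z$ is a set of vertices that must be kept. Lemma~\ref{lem:thin} is proved in Section~\ref{sec:thin}, and the other two in Section~\ref{sec:red}.

\begin{lemma}[Terminals]\label{lem:term}
In $\pl$ rounds one can find $T\supseteq K$ with $|T|\le|K|+4m/k$ and the following property. For every graph $G'$ obtained from $G$ by deleting and reweighting edges such that $L/20\preceq L'\preceq2L$, we have a Dirichlet operator for $(G',T)$ of cost $\pl$.
\end{lemma}

\begin{lemma}[Thinning]\label{lem:thin}
Suppose $|V|-1\le0.8m$ and $|T|-1\le5m/k$. Suppose we have a Dirichlet operator for $(G,T)$ of cost $\pl$ and an operator $M\approx_2L^{-1}$ of cost $R$. In $\pl(R+1)$ rounds, one can delete some edges and double the weights of some others to obtain a graph $G'$. The expected number of deleted edges is $\Omega(\alpha m)$. With probability $1-n^{O(1)}e^{-\lambda}$,
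\[
L/20\preceq L'\preceq2L\qquad\text{and}\qquad (L')^{-1}[T]\approx_{O(\lambda^{-15/2})}L^{-1}[T].
\]
\end{lemma}

\begin{lemma}[Elimination]\label{lem:elim}
Suppose at least $m/8$ vertices outside $K$ have degree at most two. In $\pl$ rounds one can find an independent set $F$ of such vertices and a reweighted minor $G'$ on $T=V\setminus F$ with $(L')^{-1}=L^{-1}[T]$. In expectation $G'$ has at most $63m/64$ edges.
\end{lemma}

\subsection{Reversible Chains and the Proof of Theorem~\ref{thm:ma}}

We call a thinning step \emph{successful} if the two displayed conclusions of Lemma~\ref{lem:thin} hold. Its set $T$ will always come from Lemma~\ref{lem:term}.

\begin{lemma}[Transfer]\label{lem:transfer}
Let two graphs be related by an elimination step or a successful thinning step, and let $L_a,L_b$ be their matrices in either order. From an operator $M\approx_\mu L_a^{-1}$ of cost $R$, with $\mu\le3/2$, we obtain an operator $M'\approx_{\mu+O(\lambda^{-15/2})}L_b^{-1}$ of cost $R+\pl$.
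\end{lemma}
\begin{proof}
For a thinning step, $L_a\succeq L_b/20$ in either order, so $M\preceq100L_b^{-1}$. Moreover $M[T]\approx_{\mu+O(\lambda^{-15/2})}L_b^{-1}[T]$. Lemma~\ref{lem:term} supplies a Dirichlet operator for both graphs. Apply Lemma~\ref{lem:twolevel} to $L_b$ with $Y=M$, $\kappa=100$ and $\gamma=e^{-\lambda}$. The resulting operator calls $M$ once.

For an elimination step, $M'=M[T]$ passes from the larger graph to the smaller. In the other direction $Z$ is diagonal, because $F$ is independent. Apply Lemma~\ref{lem:twolevel} with $\gamma=0$ and with $Y$ equal to $M$ padded with zeros.
\end{proof}

\noindent\textbf{Algorithm} \textsc{BuildChain}$(G,K,M)$. Set $G_0=G$ and $M_0=M$. For $i=0,1,\dots$, let $m_i$ be the number of edges of $G_i$ and do the following.
\begin{enumerate}
\item If $m_i\le k(|K|-1)$, stop.
\item If at least $m_i/8$ vertices outside $K$ have degree at most two, obtain $G_{i+1}$ from Lemma~\ref{lem:elim}.
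\item Otherwise choose $T$ by Lemma~\ref{lem:term}, and obtain $G_{i+1}$ from Lemma~\ref{lem:thin} using $M_i$.
\item Transfer $M_i$ to an operator $M_{i+1}$ for $G_{i+1}$ by Lemma~\ref{lem:transfer}.
\end{enumerate}

\begin{lemma}\label{lem:chain}
Let $M\approx_1L^{-1}$ have cost $R$. With probability $1-n^{O(1)}e^{-\lambda}$, \textsc{BuildChain} stops after $t=O(\lambda^7)$ steps and $\pl(R+1)$ rounds, and all its thinning steps are successful. In that case $G_t$ is a connected reweighted minor of $G$, and $L_t^{-1}[K]\approx_{O(\lambda^{-1/2})}L^{-1}[K]$.
\end{lemma}
\begin{proof}
Consider a step $i=O(\lambda^7)$ such that all earlier thinning steps were successful. By Lemma~\ref{lem:transfer}, $M_i$ has cost $R+\pl$ and approximates $L_i^{-1}$ with error $1+O(\lambda^{-1/2})\le3/2$.

We check the other hypotheses of Lemma~\ref{lem:thin} when line 3 is reached. There $|K|-1<m_i/k$, so $|T|-1\le5m_i/k$. Summing degrees outside $K$ gives
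\[
2m_i\ge3\bigl(|V(G_i)|-|K|\bigr)-2\cdot m_i/8.
\]
Hence $|V(G_i)|-1\le3m_i/4+m_i/k\le0.8m_i$.

Let $\Phi_i=m_i$ if the algorithm has neither stopped nor failed before performing step $i$, and let $\Phi_i=0$ otherwise. Both kinds of step give $\E\Phi_{i+1}\le(1-\Omega(\alpha))\E\Phi_i$. Thus $\E\Phi_i\le n^2e^{-\lambda}$ for some $i=O(\lambda/\alpha)=O(\lambda^7)$. Markov's inequality and a union bound over the steps give the stated probability. Every terminal set contains $K$, so the errors on $K$ sum to $O(\lambda^7\cdot\lambda^{-15/2})$.

Each step halves some resistances or adds some in pairs, so they keep $\pl$ bits. Each $G_i$ is a minor of $G$ itself, so by Lemma~\ref{lem:ma} the overhead of working on it does not grow with $i$.
\end{proof}

\begin{theorem}\label{thm:core}
Let $G$ be a connected graph with at most $n$ vertices, at most $n^2$ edges and integer weights in $[1,n^{O(1)}]$, and let $K\ni z$. In $\pl$ rounds, with probability at least $1-e^{-\lambda/2}$, one can construct
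\begin{enumerate}
\item an operator $M\approx_{O(\lambda^{-1/2})}L^{-1}$ of cost $\pl$;
\item a reweighted minor $H$ with $K\subseteq V(H)$, at most $k|K|$ edges, and $\SC(H,K)\approx_{O(\lambda^{-1/2})}\SC(G,K)$.
\end{enumerate}
\end{theorem}
\begin{proof}
First round all resistances to dyadic rationals with relative error at most $1/\lambda$. This is absorbed in the claimed errors.

\emph{Rebuilding a solver.} Suppose we have, for some weighting of $G$, an operator of cost $R$ that approximates the inverse with error at most $1$. Run \textsc{BuildChain} with $K=\{z\}$. The last graph is connected and has no edges, so it is the single vertex $z$, for which the empty operator is exact. Transfer this operator back up the chain. We get an operator with error $O(\lambda^{-1/2})\le1/10$. It makes no call to the given operator, so its cost is at most some $R_0=\pl$ that is independent of $R$.

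\emph{The outer loop.} Let $\cB$ be a maximum weight spanning tree, with matrix $L_\cB$. Each edge is spanned by a tree path of fewer than $n$ edges, each at least as heavy as it is. By Cauchy--Schwarz, $L\preceq n^3L_\cB$. Put $J=\lceil3\log n\rceil$ and
\[
L^{(j)}=L_\cB+2^{-j}(L-L_\cB),\qquad 0\le j\le J.
\]
Each $L^{(j)}$ belongs to a weighting of $G$. We have $L^{(0)}=L$, $L^{(j)}\approx_{\ln2}L^{(j+1)}$ and $L^{(J)}\approx_{\ln2}L_\cB$.

The operator $L_\cB^{-1}$ has cost $\pl$, since subtree sums give the currents and ancestor sums then give the potentials. Use it to rebuild a solver for $L^{(J)}$. For $j=J-1,\dots,0$, the solver for $L^{(j+1)}$ approximates $(L^{(j)})^{-1}$ with error $\ln2+1/10\le1$, and we use it to rebuild a solver for $L^{(j)}$. Each of these iterations takes $\pl(R_0+1)=\pl$ rounds, and the last one gives part~1.

For part 2, run \textsc{BuildChain}$(G,K,M)$ and output its last graph. The total failure probability is $n^{O(1)}e^{-\lambda}\le e^{-\lambda/2}$.
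\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ma}]
Take $\lambda=\Theta(\log n)$ in Theorem~\ref{thm:core} and apply Lemma~\ref{lem:refine}.
\end{proof}

\subsection{Clustering the Network and the Proof of Theorem~\ref{thm:main}}\label{sec:congest}

Simulating Theorem~\ref{thm:ma} already gives $\tO(\sqrt n+D)\log(1/\eps)$ \congest{} rounds. To remove the overhead on $D$, we build chains inside clusters of small diameter and communicate globally only $O(1)$ times per iteration. Rounds are now \congest{} rounds.

\begin{lemma}[Exponential start time clustering~\cite{MPX13,MPVX15}]\label{lem:mpx}
For $0<\beta\le1/2$, one can partition $V$ in $O(\beta^{-1}\log n)$ rounds into clusters that, with high probability, induce subgraphs of diameter $O(\beta^{-1}\log n)$. The number $N_v$ of clusters that meet the closed neighborhood of $v$ satisfies $\Pr[N_v>j]\le(1-e^{-2\beta})^j$.
\end{lemma}

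\begin{proof}[Proof of Theorem~\ref{thm:main}]
Build a BFS tree from $z$. This also gives all nodes a $2$-approximation of $D$.

\emph{Clusters.} Apply Lemma~\ref{lem:mpx} with $\beta=n^{-1/2}$, and assign every edge to the cluster of one of its endpoints, keeping internal edges in their cluster. Let $G_j$ consist of cluster $j$, its assigned edges and their endpoints. The graphs $G_j$ are edge-disjoint and connected, and they have diameter $O(\sqrt n\log n)$.

Let $K$ consist of $z$ and all vertices lying in more than one $G_j$, and let $K_j=K\cap V(G_j)$. Each $K_j$ is nonempty because $G$ is connected. Since $\E[N_v-1]\le e^{2\beta}-1$,
\[
\E\sum_j|K_j|\le1+2\sum_v\E[N_v-1]=O(\sqrt n).
\]
We generate $O(\log n)$ independent clusterings, evaluate them by one pipelined convergecast, and keep the best. With high probability it has $\sum_j|K_j|=O(\sqrt n)$. This takes $O(D)+\tO(\sqrt n)$ rounds.

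\emph{Local work.} By edge-disjointness and Lemma~\ref{lem:ma}, one Minor-Aggregation round can be simulated in all the $G_j$ at once in $\tO(\sqrt n)$ rounds. The matrix $L[V\setminus K]$ is block diagonal, and its $j$th block is the grounded Laplacian of $G_j$ with $K_j$ identified into the ground. So Theorem~\ref{thm:core}(1) and Lemma~\ref{lem:rich} give a Dirichlet operator $\tilde Z$ for $(G,K)$ that is built and applied in $\sqrt n\,\pl$ rounds.

In the same number of rounds, Theorem~\ref{thm:core}(2) gives a minor $H_j$ for each pair $(G_j,K_j)$, grounded at any vertex of $K_j$. Let $H=\bigcup_jH_j$. The graphs share only vertices of $K$, so the minimum-energy definition gives
\[
\SC(H,K)=\sum_j\SC(H_j,K_j)\approx_{O(\lambda^{-1/2})}\sum_j\SC(G_j,K_j)=\SC(G,K).
\]

\emph{Global work.} The graph $H$ has $O(k\sqrt n)$ edges. Send it to $z$ along the BFS tree in $O(D+\sqrt n\,\pl)$ rounds. Let $Y$ be the inverse of the grounded matrix $\SC(H,K)$, padded with zeros. To apply $Y$, send the $|K|$ relevant entries to $z$ and broadcast the answers, which takes $O(D+\sqrt n\,\pl)$ rounds.

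Since $\|Y\|\le2\|L^{-1}\|$ and $\|L\|,\|L^{-1}\|\le n^{O(1)}$, we have $Y\preceq n^{O(1)}L^{-1}$. Lemma~\ref{lem:twolevel} with $\gamma=e^{-\lambda}$ now gives $M\approx_{O(\lambda^{-1/2})}L^{-1}$, and $M$ calls $Y$ once. By Lemma~\ref{lem:refine}, the total number of rounds is
\[
O\bigl((D+\sqrt n\,\lambda^c)\,\lceil\log(1/\eps)/\log\lambda\rceil\bigr)
\]
for a constant $c\ge1$. Choose $\lambda=\Theta(\max\{C_0\log n,\,(D/\sqrt n)^{1/c}\})$.
\end{proof}

\section{Minor Schur Complement}\label{sec:thin}

This section proves Lemma~\ref{lem:thin}. Let $\chi_e$ be the signed incidence vector of $e$ with coordinate $z$ removed. Define
\[
a_e=\sqrt{w_e}\,L^{-1/2}\chi_e,\qquad v_e=\Pi_1a_e,\qquad \tau_e=\|a_e\|^2,\qquad \delta_e=\|v_e\|^2.
\]
Here $\tau_e$ is the leverage score of $e$, and $\delta_e$ measures its influence on the terminals. From $\sum_ea_ea_e^\top=I$ we get
\begin{equation}\label{eq:sums}
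\sum_e\tau_e=|V|-1\le0.8m,\qquad \sum_ev_ev_e^\top=\Pi_1,\qquad \sum_e\delta_e=|T|-1\le\frac{\eta m}{20}.
\end{equation}
It also follows that the $m\times m$ matrices
\[
\Gamma_{ef}=a_e^\top a_f=\sqrt{w_ew_f}\,\chi_e^\top L^{-1}\chi_f,\qquad
\Gamma^0_{ef}=a_e^\top\Pi_0a_f=\sqrt{w_ew_f}\,\chi_e^\top Z\chi_f
\]
are orthogonal projections. For an edge set $S_0$ and $e\in S_0$, put $\rho_e=\sum_{f\in S_0\setminus\{e\}}\Gamma_{ef}^2$.

\subsection{Sparsification Algorithm}

\begin{lemma}\label{lem:sketch}
Given $S_0$, in $\pl(R+1)$ rounds every $e\in S_0$ can learn estimates $\tilde\tau_e\ge0$, $\tilde\delta_e$ and $\tilde\rho_e$. With probability $1-n^{O(1)}e^{-\lambda}$, all of them have additive error at most $\eta$.
\end{lemma}
\begin{proof}
We use the sketching method of~\cite{SS11}. Let $I_{S_0}$ be the diagonal indicator matrix of $S_0$. The squared norms of row $e$ in $\Gamma$, $\Gamma^0$ and $\Gamma I_{S_0}$ are $\tau_e$, $\tau_e-\delta_e$ and $\rho_e+\tau_e^2$. All three are at most $1$, so it suffices to estimate each within $\eta/10$.

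Apply Lemma~\ref{lem:rich} to $e^{-2}M$, and use the given Dirichlet operator. This lets us multiply, in $\pl(R+1)$ rounds, by a fixed matrix $\tilde X$ within spectral distance $\eta/100$ of any one of the three matrices. Let $g_1,\dots,g_q$ be independent random sign vectors, where $q=\Theta(\lambda/\eta^2)$. By the Johnson--Lindenstrauss lemma~\cite{Ach03}, $q^{-1}\sum_j(\tilde Xg_j)_e^2$ is within a factor $1\pm\eta/100$ of the squared norm of row $e$ of $\tilde X$, except with probability $2e^{-\lambda}$. Take a union bound over the edges.
\end{proof}

\noindent\textbf{Algorithm} \textsc{Thin}$(G,T,M)$.
\begin{enumerate}
\item Put each edge into $S_0$ independently with probability $\alpha$.
\item Compute the estimates of Lemma~\ref{lem:sketch}, and let
\[
S=\{e\in S_0:\ \tilde\tau_e\le0.91,\ \tilde\delta_e\le2\eta,\ \tilde\rho_e\le2\alpha\}.
\]
\item Independently for each $e\in S$, set $x_e=-1$ with probability $(1-\tilde\tau_e)/2$, and set $x_e=1$ otherwise. Replace $w_e$ by $(1+x_e)w_e$.
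\end{enumerate}

The round bound follows from Lemma~\ref{lem:sketch}. When the estimates are accurate, every $e\in S$ satisfies
\begin{equation}\label{eq:good}
\tau_e\le0.92,\qquad\delta_e\le3\eta,\qquad\rho_e\le3\alpha.
\end{equation}

\begin{lemma}\label{lem:progress}
\textsc{Thin} deletes $\Omega(\alpha m)$ edges in expectation.
\end{lemma}
\begin{proof}
By \eqref{eq:sums}, at most $8m/9$ edges have $\tau_e>0.9$, and at most $m/20$ have $\delta_e>\eta$. Let $e$ be one of the remaining edges, of which there are at least $m/18$. It enters $S_0$ with probability $\alpha$. Given this, $\E\rho_e=\alpha(\tau_e-\tau_e^2)\le\alpha/4$, so $\rho_e\le\alpha$ with probability at least $3/4$. If so, and if the estimates are accurate, then $e\in S$ and $e$ is deleted with probability at least $0.045$.
\end{proof}

\subsection{Interaction Between Sampled Edges}

Let $N$ be the principal submatrix $\Gamma[S,S]$ with its diagonal set to zero, and let $V_S$ have the columns $v_e$ for $e\in S$.

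\begin{lemma}\label{lem:interact}
With probability $1-n^{O(1)}e^{-\lambda}$, the estimates are accurate, $\|V_S\|^2=O(\alpha)$, and $\|N\|=O(\lambda^{-3/2})$.
\end{lemma}
\begin{proof}
We bound quantities that depend on $S_0$ alone and that dominate the desired norms whenever \eqref{eq:good} holds. First,
\[
V_SV_S^\top\preceq\sum_{e\in S_0:\ \delta_e\le3\eta}v_ev_e^\top.
\]
The right side has independent terms of norm at most $3\eta$, and its mean is at most $\alpha\Pi_1$. By Lemma~\ref{lem:bern}, its norm is $O(\alpha+\eta\lambda)=O(\alpha)$.

For $N$, label the edges in advance by distinct binary strings of length $\lceil\log m\rceil$. For a proper prefix $\pi$, let $E_{\pi0}$ and $E_{\pi1}$ be the sets of edges whose labels begin with $\pi0$ and $\pi1$. Each pair of distinct edges is separated in this way by exactly one prefix. Prefixes of equal length involve disjoint sets of edges. Therefore
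\begin{equation}\label{eq:dyadic}
\|N\|\le\lceil\log m\rceil\cdot\max_\pi\bigl\|\Gamma[S\cap E_{\pi1},\,S\cap E_{\pi0}]\bigr\|.
\end{equation}

Fix $\pi$ and condition on $U=S_0\cap E_{\pi1}$. For $e\in E_{\pi0}$ let $c_e$ be the column $\Gamma[U,e]$, and let $E'=\{e\in E_{\pi0}:\|c_e\|^2\le3\alpha\}$. These are determined by $U$. An edge $e\in S\cap E_{\pi0}$ has $\|c_e\|^2\le\rho_e\le3\alpha$, so it lies in $S_0\cap E'$. Hence the squared norm of the block in \eqref{eq:dyadic} is at most
\[
\Bigl\|\sum_{e\in S_0\cap E'}c_ec_e^\top\Bigr\|.
\]
Given $U$, the edges of $E'$ are still sampled independently. The sum has mean at most $\alpha\,\Gamma^2[U,U]\preceq\alpha I$, so by Lemma~\ref{lem:bern} its norm is $O(\alpha\lambda)$. A union bound over the $O(m)$ prefixes gives $\|N\|=O(\lambda\sqrt{\alpha\lambda})=O(\lambda^{-3/2})$.
\end{proof}

\subsection{Analysis of Approximation}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
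It remains to prove the two spectral bounds. Condition on any outcome of lines 1 and 2 for which Lemma~\ref{lem:interact} holds. In particular $\|N\|\le0.02$. Let $A_S$ have the columns $a_e$ for $e\in S$, and let $X=\mathrm{diag}(x_e)$. Then
\[
L^{-1/2}L'L^{-1/2}=I+A_SXA_S^\top.
\]
By \eqref{eq:good}, $\|A_S\|^2=\|\Gamma[S,S]\|\le0.92+\|N\|\le0.94$. This proves $L/20\preceq L'\preceq2L$.

Let $\Lambda=\mathrm{diag}(x_e+\tau_e)$. Its diagonal entries have magnitude at least $0.08$. So $\Lambda+N$ is invertible, and
\[
\|(\Lambda+N)^{-1}-\Lambda^{-1}\|=\|(\Lambda+N)^{-1}N\Lambda^{-1}\|=O(\|N\|).
\]
Since $X^{-1}=X$, the Woodbury identity gives
\[
\Delta:=\Pi_1\bigl(I-(I+A_SXA_S^\top)^{-1}\bigr)\Pi_1=V_S(\Lambda+N)^{-1}V_S^\top.
\]
With $\zeta_e=1/(x_e+\tau_e)$, it follows that
\begin{equation}\label{eq:err}
\|\Delta\|\le\Bigl\|\sum_{e\in S}\zeta_ev_ev_e^\top\Bigr\|+O\bigl(\|N\|\,\|V_S\|^2\bigr).
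\end{equation}
The second term is $O(\lambda^{-3/2}\alpha)=O(\lambda^{-15/2})$. In the first term, the $\zeta_e$ are independent, $|\zeta_e|\le12.5$, and
\[
\E\zeta_e=\frac{1+\tilde\tau_e}{2(1+\tau_e)}-\frac{1-\tilde\tau_e}{2(1-\tau_e)}=\frac{\tilde\tau_e-\tau_e}{1-\tau_e^2}=O(\eta).
\]
So the mean of the sum has norm $O(\eta\|V_S\|^2)=O(\eta\alpha)$. The centered terms have norm $O(\eta)$, and their variances sum to at most $O(\eta)V_SV_S^\top$, which has norm $O(\eta\alpha)$. By Lemma~\ref{lem:bern}, the first term of \eqref{eq:err} is $O(\sqrt{\eta\alpha\lambda}+\eta\lambda)=O(\lambda^{-15/2})$ with probability $1-2ne^{-\lambda}$.

Finally, let $y$ be supported on $T\setminus\{z\}$ and put $u=L^{-1/2}y$. Then $\Pi_0u=L^{1/2}Zy=0$. Hence
\[
\bigl|y^\top L^{-1}y-y^\top(L')^{-1}y\bigr|=|u^\top\Delta u|\le\|\Delta\|\,y^\top L^{-1}y,
\]
which is the claimed approximation on $T$.
\end{proof}

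\section{Vertex and Edge Reductions}\label{sec:red}

\subsection{Choosing Terminals}

\begin{proof}[Proof of Lemma~\ref{lem:term}]
Root a maximum weight spanning tree $\cB$ at $z$. Let $s(v)$ be the sum of the $G$-degrees in the subtree of $v$, and let $h(v)=\lfloor s(v)/k\rfloor$. Call $v$ \emph{critical} if $h(v)\ge1$ and $h(v)>h(u)$ for every child $u$. Let $T$ consist of $K$ and the critical vertices. Lemma~\ref{lem:ma} computes all of this.

\emph{Size.} We claim that if $h(v)\ge1$, the subtree of $v$ has at most $2h(v)-1$ critical vertices. The values of $h$ at the children of $v$ sum to at most $h(v)$, and a child with $h=0$ has no critical vertex in its subtree. If no child has $h\ge1$, the claim is clear. If at least two do, induction gives at most $1+(2h(v)-2)$. If exactly one does, then either $v$ is not critical or that child has $h\le h(v)-1$, and induction applies in both cases. Thus there are at most $2h(z)\le4m/k$ critical vertices.

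\emph{Pieces.} Call the components of $\cB-T$ \emph{pieces}. We claim that each piece has total $G$-degree less than $k$. Let $v$ be its top vertex. If $h(v)=0$, then $s(v)<k$. Otherwise descend from $v$ through children with the same value of $h$, until reaching a critical vertex $u$. The piece avoids the subtree of $u$, so its total degree is at most $s(v)-s(u)<k$.

\emph{Preconditioning.} We show that
\begin{equation}\label{eq:vaidya}
L_\cB[F]\preceq L[F]\preceq2k^2L_\cB[F].
\end{equation}
The first inequality is clear. For the second, let $x$ vanish on $T$ and consider an edge $e=uv$. If the tree path from $u$ to $v$ avoids $T$, let $P_e$ be that path. Otherwise let $P_e$ consist of the segment from $u$ to the first terminal and the segment from the last terminal to $v$. In both cases $P_e$ has at most $2k$ edges, each at least as heavy as $e$. By Cauchy--Schwarz,
\[
w_e(\chi_e^\top x)^2\le2k\sum_{f\in P_e}w_f(\chi_f^\top x)^2.
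\]
A tree edge $f$ touches at most one piece, and $f\in P_e$ implies that $e$ has an endpoint in that piece. So $f$ lies in fewer than $k$ of the sets $P_e$. Summing over $e$ proves \eqref{eq:vaidya}.

The matrix $L_\cB[F]$ has one diagonal block for each piece. By contracting the pieces and taking $O(k)$ successive minima, every vertex of a piece can learn its whole block and the corresponding entries of a vector. Thus $L_\cB[F]^{-1}$ has cost $\pl$. For $G'$ as in the statement, \eqref{eq:vaidya} gives $L_\cB[F]/20\preceq L'[F]\preceq4k^2L_\cB[F]$. Apply Lemma~\ref{lem:rich} with $A=L'[F]$, $M=L_\cB[F]^{-1}/(4k^2)$, $\kappa=80k^2$ and $r=\kappa\lambda$.
\end{proof}

\subsection{Elimination}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Every vertex outside $K$ of degree at most two tosses a fair coin. It joins $F$ if it gets heads and none of its neighbors does. This happens with probability at least $1/8$, and $F$ is independent.

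Contract each $v\in F$ into a neighbor along one of its edges. If $v$ has two distinct neighbors, give its other edge the sum of the two resistances. Otherwise nothing remains of its edges. This is the series rule, so the resulting minor has Laplacian $\SC(G,V\setminus F)$. Each vertex of $F$ reduces the number of edges by at least one, and $\E|F|\ge m/64$.
\end{proof}

\section{Implications in Graph Algorithms}\label{sec:impl}

Theorem~\ref{thm:ma} and Lemma~\ref{lem:ma} give the following bounds.

\begin{corollary}
With high probability, a Laplacian system can be solved to accuracy $\eps$ in $\tO(D)\log(1/\eps)$ \congest{} rounds if the network excludes a fixed minor. It can be solved in $\tO(\SQ(G))\log(1/\eps)$ rounds if the topology is known.
\end{corollary}

Anagnostides et al.~\cite{ALH22} proved that $\widetilde\Omega(\SQ(G))$ rounds are necessary on every network, even one of known topology. So both bounds are universally optimal up to polylogarithmic factors for $\eps=n^{-O(1)}$. Extending this to all networks of unknown topology would follow from a near-optimal construction of shortcuts, which we do not address.

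De Vos~\cite{Vos23} computes a minimum cost maximum flow in a directed graph, with integer capacities and costs at most $W$, in $\tO(\sqrt n\,T_{\mathrm{Lap}}\log^3W)$ rounds. Here $T_{\mathrm{Lap}}$ is the cost of solving a Laplacian system to inverse polynomial accuracy. Substituting our solver gives the next bound.

\begin{corollary}
For polynomially bounded integer capacities and costs, an exact minimum cost maximum flow can be computed with high probability in $\tO(n+D\sqrt n)$ \congest{} rounds.
\end{corollary}

\appendix
\section{Lower Bound}

We prove Theorem~\ref{thm:lb} by encoding a product of $p$ matrices in a Laplacian system. Accuracy $n^{-O(p)}$ suffices to read off the product. Computing it takes either many bits or $\Omega(p)$ rounds of interaction, and in our network each round of interaction takes time $d$. Notation in this appendix is local.

\subsection{Linear Pointer Chasing}

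Let $A_1,\dots,A_p\in\{0,1\}^{s\times s}$ be independent and uniform. Alice holds the matrices with odd index and Bob holds the others. Let $u_0=e_1$ be the first unit vector, and let $u_i=A_iu_{i-1}\bmod2$. In each round of a protocol, both players simultaneously send a message of prescribed length. The next proof follows the round-by-round scheme of~\cite{NW93}. We write $H$ for Shannon entropy.

\begin{lemma}\label{lem:lpc}
Let $p\ge2$, and let $s\ge100p$ be a multiple of $p$. Consider a protocol with $p-1$ rounds and $C\le s^2/(100p^2)$ bits in total. Then $u_p$ cannot be guessed from its transcript with probability $1/2$ or more.
\end{lemma}
\begin{proof}
\emph{One multiplication.} Suppose $A$ and $u$ are independent, with $H(A)=s^2-\gamma$ and $H(u)=s-\delta$. Put $q=s/p$. For a subspace $U\subseteq\mathbb F_2^s$ of dimension at most $q$, we have $H(u)\le1+s-(s-q)\Pr[u\in U]$. Hence $\Pr[u\in U]\le(\delta+1)/(s-q)$. So the rank $r$ of $q$ independent copies of $u$ satisfies
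\[
\E r\ge q-q(\delta+1)/(s-q).
\]
Given these copies and their images under $A$, at most $2^{s(s-r)}$ choices of $A$ remain. Thus $s^2-\gamma\le qH(Au\mid u)+s(s-\E r)$, which rearranges to
\begin{equation}\label{eq:onestep}
s-H(Au\mid u)\le\frac{\gamma p}{s}+\frac{p}{p-1}(\delta+1).
\end{equation}

\emph{Induction over rounds.} By averaging, we may assume the protocol is deterministic. Let $Y_i$ consist of $u_1,\dots,u_i$ and the messages of the first $i$ rounds. Each item of $Y_i$ is a function of earlier items and one player's input. So the two inputs are independent given $Y_i$. Put $\delta_i=s-H(u_{i+1}\mid Y_i)$, and note that $\delta_0=0$.

Let $i\le p-2$, and suppose Alice holds $A_{i+1}$; the other case is symmetric. Let $Y'$ be $Y_i$ together with Bob's next message. The inputs are still independent given $Y'$, and $H(u_{i+1}\mid Y')=s-\delta_i$. Also $H(A_{i+2}\mid Y')\ge s^2-C$, because $A_{i+2}$ is independent of $u_1,\dots,u_i$. Given $Y'$, the pair formed by $u_{i+1}$ and Alice's next message is independent of $A_{i+2}$. Therefore
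\[
H(u_{i+2}\mid Y_{i+1})=H(A_{i+2}u_{i+1}\mid u_{i+1},Y').
\]
The right side of \eqref{eq:onestep} is affine in $(\gamma,\delta)$, so we can average it over $Y'$. This gives $\delta_{i+1}\le\frac p{p-1}\delta_i+Cp/s+2$. Hence $\delta_{p-1}\le3p(Cp/s+2)<s/10$.

If $u_p$ could be guessed with probability $1/2$, Fano's inequality would give $H(u_p\mid Y_{p-1})\le1+s/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Let $p\ge5$ be the largest integer with $p\equiv1\pmod4$ and $p+2\le\log(1/\eps)/\log n$. Let $\ell=pd$. Let $s=\Theta(p^2\sqrt{d\log n})$ be a multiple of $p$, with a sufficiently large implied constant.

\paragraph{A diagonally dominant system.}
The unknowns are vectors $y_{i,j}\in\mathbb R^s$ for $0\le i\le p$ and $0\le j\le\ell$. The entries of $y_{i,j}$ are placed in \emph{column} $j$ if $i$ is odd, and in column $\ell-j$ if $i$ is even. Define the integers
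\[
\Theta_0=8s^2-\tfrac34(p-1),\qquad\Theta_1=16s^2,\qquad c_\ell=\ell\Theta_1.
\]
For $0<j<\ell$, let $c_j=c_{j+1}+g_j(2\ell-j)$, where $g_j=1$ if $d$ divides $j$ and $g_j=0$ otherwise. Then $c_1=c_\ell+\frac32(p-1)\ell$, and so $c_1+2\ell\Theta_0=32s^2\ell$. Let $\mathcal S$ be the symmetric matrix of the quadratic form
\begin{align*}
&\sum_{i=0}^p\Bigl(\sum_{j=1}^\ell c_j\|y_{i,j}-y_{i,j-1}\|^2+\sum_{0<j<\ell}g_j\|y_{i,j}\|^2+\Theta_0\|y_{i,0}\|^2+\Theta_1\|y_{i,\ell}\|^2\Bigr)\\
&\qquad+\sum_{i=1}^p\Bigl(\|A_iy_{i-1,\ell}\|^2-8s\,y_{i,0}^\top A_iy_{i-1,\ell}\Bigr),
\end{align*}
where the $A_i$ are now viewed as integer matrices. Alice's matrices affect only column $0$, and Bob's only column $\ell$.

The \emph{excess} of a row is its diagonal entry minus the absolute sum of its other entries. The terms involving the $A_i$ contribute at most $5s^2<\Theta_0\le\Theta_1$ to that sum. So the excess is a positive integer in columns divisible by $d$, and it is zero in the other columns.

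Put $\xi_i=(8s)^{-i}A_i\cdots A_1e_1$ and $y^*_{i,j}=(2\ell-j)\xi_i$. The block of $\mathcal Sy^*$ at position $(i,j)$ is
\[
\begin{cases}
\bigl(c_{j+1}-c_j+g_j(2\ell-j)\bigr)\xi_i & \text{if }0<j<\ell,\\[2pt]
32s^2\ell\,\xi_i-4s\ell A_i\xi_{i-1} & \text{if }j=0,\\[2pt]
(\ell\Theta_1-c_\ell)\xi_i+\ell A_{i+1}^\top(A_{i+1}\xi_i-8s\,\xi_{i+1}) & \text{if }j=\ell,
\end{cases}
\]
where terms containing $A_0$ or $A_{p+1}$ are omitted. All these blocks vanish, except that the block at $(0,0)$ equals $32s^2\ell e_1$. Thus $f=\mathcal Sy^*$ does not depend on the players' inputs.

\paragraph{The network.}
We use Gremban's double cover~\cite{Gre96}. Each scalar unknown $v$ becomes two nodes $v^+$ and $v^-$ in its column. A negative entry $\mathcal S_{uv}$ gives edges $u^+v^+$ and $u^-v^-$. A positive off-diagonal entry gives edges $u^+v^-$ and $u^-v^+$. These edges have weight $|\mathcal S_{uv}|$.

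Each column divisible by $d$ also has a \emph{hub}, joined to every $v^\pm$ in that column with weight equal to the excess of $v$. Each hub is joined to a common \emph{center} by its own \emph{spoke}, a path of $d$ unit edges. The number of nodes is
\[
O(p^2sd)=O(p^4d^{3/2}\sqrt{\log n})=o(n).
\]
We attach unit-weight leaves to the center until there are $n$ nodes. The diameter is $\Theta(d)$, and all weights are polynomially bounded positive integers.

Set $b_{v^\pm}=\pm f_v$, and $b=0$ elsewhere. The potential that equals $\pm y^*_v$ at $v^\pm$ and zero at all other nodes solves $\cL x=b$. For $v$ in a column with a hub, the effective resistance between $v^+$ and $v^-$ is at most $2$. Hence $\|b\|_{\cL^\dagger}\le32\sqrt2\,s^2\ell$, and for such $v$ any solution of accuracy $\eps$ satisfies
\[
|x_{v^+}-x_{v^-}-2y^*_v|\le64s^2\ell\eps<2\ell(8s)^{-p}.
\]
The last step uses $\eps\le n^{-p-2}\le(8s)^{-p-2}$. Now $2y^*_{p,0}$ equals $4\ell(8s)^{-p}$ times the integer vector $A_p\cdots A_1e_1$. So the outputs in the column of the player holding $A_p$ determine $u_p$.

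\paragraph{Simulation.}
Suppose an algorithm stops within $R\le\ell/4$ rounds. The players simulate it with public randomness. After $t$ rounds, Alice knows the states of all nodes in columns less than $\ell-t$, including their hubs and spokes. Bob knows the same for the columns greater than $t$. This holds at $t=0$, and each player can advance one round provided that they know what the center sends.

Divide time into phases of $d$ rounds. After each phase, the players exchange the messages that the hubs sent into their spokes during that phase. Alice reports the hubs in columns up to $\ell/2$, and Bob reports the rest. At the start of the next phase, both can therefore compute the states of the center, its leaves and all interior spoke nodes. The hubs are at distance $d$ from the center, so these states determine everything the center sends during that phase.

The simulation uses $\lceil R/d\rceil\le p-2$ rounds of communication and $O(pR\log n)=O(p^2d\log n)$ bits. In one more round, the player holding $A_p$ announces $u_p$ with $s$ bits. By the choice of $s$, the total is at most $s^2/(100p^2)$ bits. This contradicts Lemma~\ref{lem:lpc}. Hence $R>pd/4=\Omega(d\log(1/\eps)/\log n)$. \qed

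\end{document}
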